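# Isotopy uniqueness and Legendrian diagrams for the canonical contact structure of every normal surface singularity

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the link of any normal complex surface singularity carries only one Milnor fillable contact structure up to isotopy and co-orientation. This answers a question of Caubel, Némethi and Popescu-Pampu. We also give a Legendrian handlebody diagram for this structure whose underlying 4-manifold is the minimal resolution. The exceptional curve may have components of any genus, cycles, and arbitrary singular points.

## 1. Introduction

Let $(X,0)$ be a normal complex surface singularity, assumed not smooth. Let $Y$ be its oriented link and $\xi_{can}$ the contact structure given by the complex tangencies. Contact structures are positive and co-oriented, and $\bar\xi$ denotes $\xi$ with the opposite co-orientation. A contact manifold is *Milnor fillable* if it is contactomorphic to the contact link of some normal surface singularity.

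Let $E=\bigcup_v E_v$ be the exceptional curve of the minimal resolution, $W$ a compact regular neighbourhood of $E$, and $Q=(E_v\cdot E_w)$. Let $g_v$ be the geometric genus of $E_v$, and put
$$k_v=K\cdot E_v=2p_a(E_v)-2-E_v^2 .$$
Minimality means that all $k_v\ge0$. The vector $k=(k_v)$ vanishes exactly for the Du Val (ADE) singularities.

Caubel, Némethi and Popescu-Pampu [CNP] proved that all Milnor fillable structures on $Y$ are contactomorphic, and asked whether they are isotopic [CNP, Remark 4.10]. A second problem is to present $\xi_{can}$ by a Legendrian diagram.

### Previous results

* Bhupal and Ozbagci [BO2] solved both problems for simple elliptic and cusp singularities, using the classification of tight contact structures on torus bundles.
* Diagrams for certain plumbing trees appear in [Oz, BO1]. The recent paper [BO3] treats the case where $E$ is a normal crossing tree of smooth rational curves.
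* Cavallo and Matkovič [CM] classified, up to isotopy, the fillable contact structures on negative-definite Seifert spaces over $S^2$. All are Legendrian surgeries on a diagram of the minimal resolution.
* For general links, it was known that orientation-preserving diffeomorphisms preserve the *homotopy class* of the unoriented plane field $\xi_{can}$; see the discussion following [PP, Theorem 9.7].

### New results

We solve both problems for all normal surface singularities.

**Theorem A.** *Every Milnor fillable contact structure on $Y$ is isotopic to $\xi_{can}$ or to $\bar\xi_{can}$. Both are Milnor fillable, and they are isotopic to each other if and only if $(X,0)$ is Du Val. In particular, every orientation-preserving diffeomorphism of $Y$ is isotopic to one preserving the plane field $\xi_{can}$.*

In Section 2 we construct from $E$ an explicit oriented Legendrian link $\Lambda=\bigcup_v\Lambda_v$ in the boundary of a Stein 1-handlebody $H$. Call an integer vector $r=(r_v)$ *admissible* if $|r_v|\le k_v$ and $r_v\equiv k_v \pmod 2$. Stabilize $\Lambda_v$ positively $(k_v+r_v)/2$ times and negatively $(k_v-r_v)/2$ times, and attach Stein 2-handles along the result. This gives a Stein domain $W_r$ with boundary contact structure $\xi_r$.

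**Theorem B.**

1. *For every admissible $r$ there is an orientation-preserving diffeomorphism $W_r\cong W$ under which $\langle c_1(W_r),[E_v]\rangle=r_v$.*
2. *The structure $\xi_r$ is contactomorphic to $\xi_{can}$ if and only if $r=\pm k$, that is, if and only if all stabilizations have the same sign.*
3. *Under the identifications in (1), the $\prod_v(k_v+1)$ structures $\xi_r$ on $Y$ are pairwise non-isotopic. Every Milnor fillable structure on $Y$ is isotopic to $\xi_k$ or $\xi_{-k}$.*

Neither proof uses a classification of contact structures on $Y$. For Theorem A we find a convex set of contact forms determined by the topology of $Y$. For Theorem B we make $E$ Lagrangian for the real part of a holomorphic 2-form, and deform a primitive of this real form to the canonical contact form.

### Results we quote

Besides Gray's theorem and the Weinstein–Eliashberg handle construction, we use the following.

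**(Q1)** [Gr] A compact connected curve $D=\bigcup D_j$ with negative definite intersection matrix in a smooth complex surface contracts to a normal point. There are integers $m_j>0$ such that $(\sum m_iD_i)\cdot D_j<0$ for all $j$, and then $\mathcal O(-\sum m_iD_i)$ has a positively curved metric near $D$.

**(Q2)** [CNP] Any two Milnor fillable structures on an oriented 3-manifold are contactomorphic. They are Stein fillable [BdO], hence tight.

**(Q3)** [PP, Theorem 9.7]; see also [NP, Theorem 2.3.1]. The minimal normal crossings resolution gives $Y$ a *plumbing structure*: one torus for each double point, and fibrations of the complementary pieces by unoriented circles. This structure is invariant up to isotopy under every orientation-preserving diffeomorphism of $Y$.

**(Q4)** [Ho, Theorem 2.3], [DGS, §1]. Let $U$ be a standard convex neighbourhood of a Legendrian knot and let $l\ge0$. Replace $U$ by a solid torus whose meridian is the contact framing minus $l+1$. Every tight contact structure on the new solid torus with the given boundary characteristic foliation is obtained by Legendrian surgery in $U$ on an $l$-fold stabilization of the knot.

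**(Q5)** [Go, Proposition 2.3 and §4]. The first Chern class of a Stein handlebody is represented by the cocycle of rotation numbers. If a contact structure with torsion Chern class is the field of complex tangencies on the boundary of a compact almost complex 4-manifold, then $c_1^2-2\chi-3\operatorname{sign}$ of that 4-manifold is an invariant of the contact structure.

**(Q6)** [LM, Theorem 1.2]. Stein structures on a 4-manifold which induce isotopic contact structures have the same first Chern class.

## 2. The diagram

### 2.1. The Legendrian link of a plane curve germ

Let $C\subset(\mathbb C^2,0)$ be a reduced germ with no branch tangent to $\{x=0\}$. Let $y=\varphi_1(x),\dots,\varphi_d(x)$ be its Puiseux roots and put $G_i(x)=\int_0^x\varphi_i\,dx$. For small $\varepsilon>0$, the graphs
$$z=\operatorname{Re}G_i(\varepsilon e^{i\theta}),\qquad i=1,\dots,d,$$
form a closed front without cusps for $(J^1S^1,\,dz-p\,d\theta)$. Orient it by increasing $\theta$. Let $\Lambda(C)\subset(S^3,\xi_{std})$ be the Legendrian satellite, with this pattern, of the unknot with $tb=-1$. Such fronts are the Stokes diagrams used in [STWZ]. Legendrian links of plane curve singularities are studied in [Ca].

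A smooth germ gives the standard unknot, and a node gives the positive Hopf link of two standard unknots. For coprime $a<b$, the germ $y^a=x^b$ gives the $(a,b)$ torus knot with $tb=ab-a-b$.

Choose $c_0>0$ with $|\varphi_i(x)|\le c_0|x|/2$ near $0$. Choose a smooth positive function $\|\cdot\|$ on $\mathbb C^2\setminus0$ which depends only on $|x|,|y|$, is homogeneous of degree one, and equals $|x|$ where $|y|\le c_0|x|$. Put
$$S_\varepsilon=\{\|(x,y)\|=\varepsilon\},\qquad L=C\cap S_\varepsilon .$$

**Lemma 1.** *For small $\varepsilon$ the following hold.*

(a) *The link $\Lambda(C)$ is embedded. Its Legendrian isotopy class, with components oriented and labelled by the branches, depends only on the equisingularity type of $C$.*

(b) *Let $\lambda$ be a positive contact form on $S_\varepsilon$ such that $d\lambda=\operatorname{Re}(dx\wedge dy)$ and $L$ is Legendrian. Then $(S_\varepsilon,\ker\lambda,L)\cong(S^3,\xi_{std},\Lambda(C))$.*

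*Proof.* The sphere $S_\varepsilon$ is star-shaped, so $\lambda_0=\frac12\operatorname{Re}(x\,dy-y\,dx)$ defines the standard contact structure on it. On the solid torus $N=\{|x|=\varepsilon,\ |y|\le c_0\varepsilon\}$ write $x=\varepsilon e^{i\theta}$ and $xy=2z-ip$. Then $\lambda_0=dz-p\,d\theta$. The core of $N$ is cut out by the Lagrangian plane $\{y=0\}$, so it is the standard unknot.

For $s\in[0,1]$ consider the strands
$$p=-\operatorname{Im}(x\varphi_i),\qquad z=\tfrac{1-s}{2}\operatorname{Re}(x\varphi_i)+s\operatorname{Re}G_i .$$
They lie in the interior of $N$. They form $L$ for $s=0$ and $\Lambda(C)$ for $s=1$. Let $cx^\rho$ be the leading term of $\varphi_i-\varphi_j$, and put $u=cx^{\rho+1}$. The $p$- and $z$-coordinates of strands $i$ and $j$ differ by
$$-\operatorname{Im}u+o(|u|)\qquad\text{and}\qquad\Big(\tfrac{1-s}2+\tfrac s{\rho+1}\Big)\operatorname{Re}u+o(|u|).$$
For small $\varepsilon$ these never vanish together. Thus we have an isotopy of embedded links.

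(a) The roots of two equisingular germs transverse to $\{x=0\}$ can be matched, compatibly with monodromy and with the labelling of branches, so that $\operatorname{ord}(\varphi_i-\varphi_j)=\operatorname{ord}(\varphi_i'-\varphi_j')$. The series $(1-t)\varphi_i+t\varphi_i'$ have the same orders of differences for all but finitely many $t\in\mathbb C$. Along a path from $0$ to $1$ avoiding these values the estimate above is uniform. This gives a Legendrian isotopy.

(b) The isotopy in $s$ moves points only in the $z$-direction. Extend it using a time-dependent multiple of $\partial_z$ supported in the interior of $N$. The resulting diffeomorphism $\Psi(\theta,p,z)=(\theta,p,z+f)$ takes $L$ to $\Lambda(C)$, and $\Psi^*\lambda_0=\lambda_0+df$. The positive contact forms $\lambda$ and $\Psi^*\lambda_0$ have the same differential, and both vanish on $TL$. So their convex combinations are contact forms for which $L$ is Legendrian. Apply Gray's theorem and Legendrian isotopy extension. ∎

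### 2.2. Ribbon handles

A *ribbon handle* is the Weinstein 1-handle at the origin of $T^*\mathbb R^2$ with Liouville field
$$-\sigma q_1\partial_{q_1}+\sigma q_2\partial_{q_2}+(1+\sigma)p_1\partial_{p_1}+(1-\sigma)p_2\partial_{p_2},\qquad 0<\sigma<1,\tag{1}$$
together with the Lagrangian band $\{p=0\}$. We attach it at two points of an oriented Legendrian link, gluing the ends of the band to arcs of the link compatibly with orientations. The link changes by surgery along the band. This is a coupled handle attachment as in [EGL].

The result depends only on the two points up to isotopy along the link. Indeed, germs of Darboux charts adapted to an oriented Legendrian arc form a connected space, and $\sigma$ can be varied by Gray's theorem.

In a front diagram, one pushes two cusps into the feet of a 1-handle, so that two parallel strands run over the handle. If the feet lie on different components of the 4-manifold, the operation is Legendrian connected sum.

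### 2.3. The link $\Lambda$

Let $O$ be the set of singular points of the reduced curve $E$. If $E$ is smooth, let $O$ consist of one point of $E$.

1. For each $o\in O$ take a standard 4-ball with the link $\Lambda(E,o)$ in its boundary. Label each component by the index $v$ of the curve $E_v$ containing the corresponding branch. Let $\ell_v\ge1$ be the total number of components labelled $v$.
2. For each $v$ attach $2g_v+\ell_v-1$ ribbon handles with feet on the components labelled $v$, in any way that turns these components into a single knot $\Lambda_v$. For example, join them by $\ell_v-1$ handles and add $g_v$ pairs of handles with interleaved feet.

This defines $H$ and $\Lambda\subset\partial H$. Theorem B holds for every choice in step 2.

**Examples.** For a simple elliptic singularity with $E^2=-n$ we get two 1-handles and one knot, stabilized $n$ times, as in [BO2]. A normal crossing tree of smooth rational curves gives a connected sum of Hopf links, as in [BO3]. If $E$ is an irreducible rational curve with unibranch singularities $C_1,\dots,C_l$ and $E^2=-n$, we get the knot $\Lambda(C_1)\#\cdots\#\Lambda(C_l)$ in $S^3$, stabilized $2p_a(E)-2+n$ times.

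**Lemma 2.** *Each $\Lambda_v$ has rotation number $0$ with respect to any complex trivialization of $TH$. Moreover $\bar\xi_r$ is contactomorphic to $\xi_{-r}$.*

*Proof.* Scaling $(p,z)$ to zero gives a Legendrian regular homotopy from each component of $\Lambda(C)$ to a cover of the standard unknot. So these components have rotation number $0$.

The bands, together with the Liouville trajectories through the links, form an oriented Lagrangian cobordism from the components labelled $v$ to $\Lambda_v$. The phase of the complex determinant of its tangent planes is a map to $S^1$ whose degree on each end is the total rotation number of that end. Hence $\operatorname{rot}\Lambda_v=0$.

The map $(x,y)\mapsto(x,-y)$ sends $\lambda_0$ to $-\lambda_0$. It sends $\Lambda(C)$, with its orientation, to the link of the equisingular germ with roots $-\varphi_i$. By Lemma 1(a), $S^3$ therefore has a co-orientation reversing contactomorphism preserving each oriented component of $\Lambda(C)$. After sliding along the link, we may assume that it fixes the feet of the handles. The involution $p\mapsto-p$ extends it over the ribbon handles.

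We obtain a co-orientation reversing contactomorphism of $\partial H$ preserving each oriented $\Lambda_v$. It exchanges positive and negative stabilizations. ∎

## 3. Recognizing the canonical contact structure

Let $D=\bigcup D_j$ be a compact connected negative definite normal crossing curve in a smooth complex surface. Components may cross themselves.

We use holomorphic charts in which $D=\{y=0\}$ or $D=\{xy=0\}$. Write $\theta_x,\theta_y$ for the arguments of $x,y$, and $R_x,R_y$ for the real radial fields $|x|\partial_{|x|}$, $|y|\partial_{|y|}$. The *log coframe* is

* $d\operatorname{Re}x,\ d\operatorname{Im}x,\ d\log|y|,\ d\theta_y$ at a smooth point of $D$;
* $d\log|x|,\ d\theta_x,\ d\log|y|,\ d\theta_y$ at a double point.

Its volume form is denoted by $\mathrm{vol}$. **All estimates of forms and vector fields refer to this coframe.** The letters $c,c'$ denote positive constants. At a double point put $\varrho^2=|x|^2+|y|^2$.

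Give each $D_j$ a weight $m_j>0$. In a chart, let $m,n$ be the weights of $\{x=0\}$ and $\{y=0\}$, with $m=0$ at a smooth point. A *log pair* consists of a function $\psi$ and a 1-form $\gamma$, defined on a neighbourhood of $D$ with $D$ removed, such that:

* $\psi-m\log|x|-n\log|y|$ and $\gamma-m\,d\theta_x-n\,d\theta_y$ extend smoothly over $D$;
* the smooth form $\kappa=d\gamma$ is positive on $TD$ at smooth points, and on every complex line at double points.

The next lemma is a simple case of ideas of McLean [Mc].

**Lemma 3.** *For a log pair, write $d\psi\wedge\gamma\wedge\kappa=A_2\,\mathrm{vol}$. Then $A_2\ge c$ near a smooth point of $D$, and $A_2\ge c\varrho^2$ near a double point. For large $T$, the hypersurface $Y_T=\{\psi=-T\}$ with the structure $\ker\gamma$ is contactomorphic to the contact link of the singularity obtained by contracting $D$.*

*Proof.* Near a smooth point,
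$$\kappa=\kappa_0(x)\,d\operatorname{Re}x\wedge d\operatorname{Im}x+O(|y|),\qquad\kappa_0>0,\tag{2}$$
so $A_2=n^2\kappa_0+O(|y|)$. Near a double point, $\kappa=O(\varrho^2)$ and
$$d\psi\wedge\gamma=(m\,d\log|x|+n\,d\log|y|)\wedge(m\,d\theta_x+n\,d\theta_y)+O(\varrho).$$
Hence $A_2=\kappa(e,Je)+O(\varrho^3)$, where $e=nR_x-mR_y$. Since $\kappa(e,Je)\ge c\varrho^2$, the estimates follow. In particular, $Y_T$ is smooth and $\gamma$ is a positive contact form on it for large $T$.

Log pairs, with varying weights, form a convex set, and the estimates are uniform along segments. By Gray's theorem it suffices to identify the contact manifold for one pair.

Let $\psi$ be the logarithm of the norm of the canonical section of $\mathcal O(\sum m_jD_j)$, using the metric dual to that in (Q1). Let $\gamma=d^c\psi$, normalized by $d^c\log|y|=d\theta_y$. Then $\kappa$ is Kähler, and $\ker\gamma$ is the field of complex tangencies of $Y_T$.

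Let $\psi'$ be the logarithm of the Euclidean distance to the singular point in a local embedding. Pass to a further blow-up on which the maximal ideal becomes invertible. There, each function $(1-t)\psi+t\psi'$ has the local form $m\log|x|+n\log|y|+(\text{smooth})$, with positive weights on all exceptional curves. These functions therefore have no critical points near the exceptional curve, uniformly in $t\in[0,1]$. Their level sets are strictly pseudoconvex, and for $t=1$ they are the usual links. Apply Gray's theorem. ∎

## 4. Invariance under diffeomorphisms

**Proposition 4.** *For every orientation-preserving diffeomorphism $\phi$ of $Y$, the structure $\phi^*\xi_{can}$ is isotopic to $\xi_{can}$ or $\bar\xi_{can}$.*

*Proof.* **Step 1: a model.** The following model is close to that of Gay and Stipsicz [GS]. By (Q2), we may assume that the minimal normal crossings resolution is a holomorphic plumbing of line bundles $N_j\to\Sigma_j$ of degrees $e_j$. At each double point the base and fibre coordinates are exchanged.

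Choose weights as in (Q1), and then $\delta>0$ so small that
$$-m_je_j-\sum_h(m_h+\delta^2)>0\quad\text{for all }j.\tag{3}$$
Here $h$ runs over the plumbing points of $\Sigma_j$, and $m_h$ is the weight of the other branch at $h$.

Let $\chi$ be a nonincreasing function equal to $1$ near $0$ and to $0$ near $\delta$. In each plumbing bidisc $|x|,|y|\le\delta$ put
$$\psi=m\log|x|+n\log|y|,\qquad\gamma=\big(m+|x|^2\chi(|y|)\big)d\theta_x+\big(n+|y|^2\chi(|x|)\big)d\theta_y .$$

Let $\Sigma_j^\circ$ be $\Sigma_j$ with the open plumbing discs removed. Over the boundary of $\Sigma_j^\circ$, close to the zero section, these formulas say that $\psi/m_j$ is the logarithm of a Hermitian norm on $N_j$ and that $\gamma/m_j$ is a connection form for the circle action. Extend the norm and the connection over $\Sigma_j^\circ$.

There $d\gamma$ is the pull-back of a 2-form on $\Sigma_j^\circ$ which is positive near the boundary. By Stokes' theorem its integral is $2\pi$ times the number in (3). After changing the connection in the interior, we may assume that it is positive everywhere. Now $(\psi,\gamma)$ is a log pair. By Lemma 3 we may take $(Y,\xi_{can})=(Y_T,\ker\gamma)$.

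**Step 2: a convex set of contact forms.** The manifold $Y_T$ is the union of circle bundles $M_j\to\Sigma_j^\circ$ and of *necks* $[0,1]\times T^2$, one in each bidisc. On a neck use coordinates $(t,\theta_x,\theta_y)$, where $t$ increases with $|x|$.

Define a field $\mathcal C$ of convex cones in $TY_T$ as follows. In the interior of $M_j$, it is the ray tangent to the oriented fibre. On a neck, it is the quadrant spanned by $\partial_{\theta_x}$ and $\partial_{\theta_y}$. Call a positive contact form *adapted* if it is positive on $\mathcal C\setminus0$ and its Reeb field lies in $\mathcal C$.

The form $\gamma$ is adapted. On $M_j$ this is clear. On a neck, $|y|$ decreases as $t$ increases, so $\gamma=f(t)d\theta_x+g(t)d\theta_y$ with $f,g>0$ and $f'\ge0\ge g'$. Its Reeb field is a positive multiple of $-g'\partial_{\theta_x}+f'\partial_{\theta_y}$.

Adapted forms make up a convex set. To see this, fix a positive volume form $\upsilon$. If $\alpha_0,\alpha_1$ are adapted, then $d\alpha_i=\iota_{X_i}\upsilon$ with $X_i\in\mathcal C\setminus0$. For $\alpha=(1-s)\alpha_0+s\alpha_1$ we have $d\alpha=\iota_X\upsilon$ with $X=(1-s)X_0+sX_1\in\mathcal C\setminus0$. Thus
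$$\alpha\wedge d\alpha=\alpha(X)\,\upsilon>0,$$
and $\alpha$ is adapted. By Gray's theorem, all adapted forms define isotopic contact structures.

**Step 3: straightening $\phi$.** By (Q3) and uniqueness of collars in the base surfaces, we can isotope $\phi$ so that it permutes the $M_j$, preserves the unoriented fibrations on their neighbourhoods, and permutes the necks.

Consider one neck. Name the coordinates $x,y$ of its image so that $\phi$ preserves the ends $t=0$ and $t=1$. The frame $(\partial_t,\partial_{\theta_x},\partial_{\theta_y})$ has the same orientation sign in all necks and for either naming, because the charts are holomorphic.

A fibre-preserving diffeomorphism of a torus is isotopic, through such maps, to a linear one. So a fibre-preserving isotopy near the two boundary tori puts $\phi$ in the form $(t,\theta)\mapsto(t,A\theta)$ near each end. The matrix $A$ is the same at both ends, since it is the map induced on $H_1$ of the neck.

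The fibres at the two ends are the two coordinate circles, so $A$ is diagonal. Since $\det A=1$, we get $A=\pm I$. The sign records whether $\phi$ preserves or reverses the fibre orientation on *both* adjacent pieces. The graph is connected, so there is a single sign $\epsilon=\pm1$ for all pieces and necks.

A diffeomorphism of $[0,1]\times T^2$ which is the identity near the boundary is isotopic relative to the boundary to a torus twist $(t,\theta)\mapsto(t,\theta+u(t))$ [Wa]. Hence we may assume that
$$\phi(t,\theta)=(t,\epsilon\theta+u(t))$$
on every neck. Now $d\phi(\mathcal C)=\epsilon\,\mathcal C$ everywhere. Therefore $\epsilon\,\phi^*\gamma$ is adapted, and Step 2 finishes the proof. ∎

## 5. The canonical structure is a surgery on $\Lambda$

In this section we prove Theorem B(1), and show that $\xi_{can}\cong\xi_r$ for some admissible $r$.

### 5.1. A model with a holomorphic 2-form

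Consider a normal crossing curve $\bigcup D_j$, a holomorphic 2-form $\Omega$, and a vector field $R_j$ defined near each $D_j$. Call these data *monomial* at a point if there is a chart centred there of one of the following kinds.

* The curve is $D_j=\{y=0\}$, with $R_j=R_y$ and $\Omega=y^b\,dx\wedge\frac{dy}y$.
* The curve is the union of $D_i=\{x=0\}$ and $D_j=\{y=0\}$, with $R_i=R_x$, $R_j=R_y$ and $\Omega=x^ay^b\,\frac{dx}x\wedge\frac{dy}y$.

Here $a=a_i$ and $b=a_j$ are positive integers, the *exponents* of the components.

Blowing up the centre of such a chart preserves this property. The old vector fields lift, and the new curve receives the lift of $R_x+R_y$. One checks this with the substitutions $(x,y)=(x',x'y')$ and $(x,y)=(x'y',y')$. At the other points of a coordinate axis $\{y=0\}$, take $x^a/a-\mathrm{const}$ as the new coordinate $x$. The same computation applies to the first blow-up of $(\mathbb C^2,dx\wedge dy)$.

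For $o\in O$, regard $(E,o)$ as a germ in $(\mathbb C^2,dx\wedge dy)$. Take an embedded resolution with at least one blow-up. We call the compact curves it creates *auxiliary*. They carry monomial data.

Each branch of the strict transform meets an auxiliary curve transversally at a smooth point. Replace that branch by the curve $\{x=0\}$ in a monomial chart at this point. Blowing down gives a germ $C_o$ with the same resolution process as $(E,o)$, so the two germs are equisingular.

Let $\Sigma_v$ be the normalization of $E_v$, and let $o_1,\dots,o_{\ell_v}\in\Sigma_v$ be the points over $O$. Let $b_i$ be the exponent of the auxiliary curve met by the branch at $o_i$. Choose one further point $\infty_v\in\Sigma_v$, and put
$$N_v=K_{\Sigma_v}\Big(-k_v\infty_v-\sum_i(b_i-1)o_i\Big).$$
Let $\eta_v$ be the pull-back of the tautological 1-form under the natural map $N_v\to K_{\Sigma_v}$. This map is holomorphic because $k_v\ge0$. Equip $N_v$ with $\Omega=d\eta_v$ and with the fibrewise radial field $R_v$.

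Near $o_i$, with base coordinate $y$ and fibre coordinate $x$, we have $\eta_v=xy^{b_i-1}dy$ and $\Omega=y^{b_i}dx\wedge\frac{dy}y$. Using these coordinates, plumb neighbourhoods of the zero sections to the monomial charts chosen above.

We obtain a complex surface containing a compact normal crossing curve $D$, made of the auxiliary curves and the $\Sigma_v$. It carries a global holomorphic 2-form $\Omega$. The data are monomial, with exponent $1$ on $\Sigma_v$, except at the points $\infty_v$. Near $\infty_v$, with base coordinate $x$ and fibre coordinate $y$,
$$\eta_v=yx^{k_v}dx.\tag{4}$$
Scale $x$ so that the disc $\Delta_v=\{|x|\le1\}$ lies in this chart, away from the plumbing discs.

Now blow down the auxiliary curves. The image $E'$ of $D$ has the same geometric genera and equisingularity data as $E$. The form $\Omega$ descends, and its divisor is $\sum_v k_v\cdot(\text{fibre over }\infty_v)$. Thus $K\cdot E_v'=k_v$, and adjunction gives $(E_v')^2=E_v^2$.

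It follows that $E'$ and $E$ have diffeomorphic oriented regular neighbourhoods, with $[E'_v]$ corresponding to $[E_v]$. By (Q1) and (Q2) they have contactomorphic links. **From now on we replace $E$ by $E'$.**

### 5.2. A Liouville form

Put $\omega=\operatorname{Re}\Omega$. Where $\Omega\ne0$, this form is symplectic and induces the complex orientation, and complex curves are Lagrangian. Near $D_j$, the field $R_j/a_j$ is a Liouville field for $\omega$. We now patch these fields together.

Away from the points $o_i$ and $\infty_v$, taking real parts identifies $(N_v,\operatorname{Re}\eta_v)$ with the real cotangent bundle of $\Sigma_v$ and its tautological form.

The surface $\Sigma_v\setminus\operatorname{int}\Delta_v$ is obtained from discs around the $o_i$ by attaching bands in the pattern chosen in §2.3. Choose a Morse function $h$ on it realizing this decomposition, with minima $o_i$. Choose a vector field $\zeta$ on $\Sigma_v$ with the following properties.

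* Outside $\operatorname{int}\Delta_v$ it is gradient-like for $h$, and its stable arcs are the cores of the bands.
* It equals $R_y/b_i$ near $o_i$, and $-q_1\partial_{q_1}+q_2\partial_{q_2}$ in coordinates near each saddle.
* It equals $-R_x$ near $\partial\Delta_v$, and it vanishes near $\infty_v$.

Let $\tilde\zeta$ be its cotangent lift, a fibrewise linear Hamiltonian field. Near $o_i$ it equals $R_y/b_i-R_x$, so it is smooth on all of $N_v$.

Let $\sigma,\tau>0$ be small parameters. Away from the double points of $D$, define
$$Z=R_j/a_j\ \text{ near an auxiliary curve }D_j,\qquad Z=R_v+\sigma\tilde\zeta\ \text{ near }\Sigma_v,\tag{5}$$
and put $\lambda=\iota_Z\omega$.

In a monomial chart at a double point, put $w=x^ay^b$ and
$$\eta_x=\tfrac1a\iota_{R_x}\Omega=\frac wa\frac{dy}y,\qquad\eta_y=\tfrac1b\iota_{R_y}\Omega=-\frac wb\frac{dx}x .$$
Then $\eta_x-\eta_y=dw/(ab)$. Fix a smooth function $\chi_0:\mathbb R\to[0,1]$ equal to $0$ on $(-\infty,-1]$ and to $1$ on $[1,\infty)$. Put
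$$\chi=\begin{cases}\chi_0(\tau\log|y/x|)&\text{if both branches are auxiliary,}\\(1-\sigma)\,\chi_0(\tau\log|y/x|)&\text{if }\{x=0\}\subset\Sigma_v.\end{cases}$$
Define
$$\lambda=\operatorname{Re}\Big(\eta_y+\frac{d(\chi w)}{ab}\Big)=\operatorname{Re}\big(\chi\eta_x+(1-\chi)\eta_y\big)+\frac{\operatorname{Re}w}{ab}\,d\chi .$$
In the log coframe, $\omega/|w|$ is uniformly nondegenerate and $d\chi=O(\tau)$. So the Liouville field of $\lambda$ is
$$Z=\frac\chi aR_x+\frac{1-\chi}bR_y+O(\tau).\tag{6}$$

Near any point of the axes other than the origin, $\chi$ is constant and $Z$ agrees with (5). Thus we have a primitive $\lambda$ of $\omega$ on a neighbourhood of $D$, smooth away from the double points.

### 5.3. The main estimate

Fix the log pair $(\psi,\gamma=d^c\psi)$ from the proof of Lemma 3. For each $o\in O$, make a coordinate change in $SL_2(\mathbb C)$ so that §2.1 applies to $C_o$. Let $\nu_o=\log\|\cdot\|$, with $\|\cdot\|$ as in §2.1.

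**Lemma 5.** *Choose $\sigma$ sufficiently small, and then $\tau$ sufficiently small. Then:*

(i) *$Z\psi\ge c>0$ on a neighbourhood of $D$ with $D$ removed.*

(ii) *On such a set, $\alpha_t=\lambda+t\gamma$ satisfies $d\psi\wedge\alpha_t\wedge d\alpha_t>0$ for all $t>0$. The same holds for $t=0$ away from the fibres over the $\infty_v$.*

(iii) *$Z\nu_o>0$ on a punctured neighbourhood of $o$ in $\mathbb C^2$.*

*Proof.* The form $d\psi\wedge\gamma$ has type $(1,1)$, while $\omega$ has type $(2,0)+(0,2)$. Hence $d\psi\wedge\gamma\wedge\omega=0$, and
$$d\psi\wedge\alpha_t\wedge d\alpha_t=(A_0+tA_1+t^2A_2)\,\mathrm{vol}.$$
Here $A_2$ is as in Lemma 3, and
$$A_0\,\mathrm{vol}=d\psi\wedge\lambda\wedge\omega=\tfrac12(Z\psi)\,\omega^2,\qquad A_1\,\mathrm{vol}=d\psi\wedge\lambda\wedge\kappa .$$
Let $\mu$ be the norm of $\Omega$ in the log coframe, so that $\omega^2$ is a positive constant times $\mu^2\,\mathrm{vol}$.

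Off $D$, the function $\mu$ can vanish only on the fibres over the $\infty_v$. Where it vanishes, $A_0=A_1=0<A_2$. So for (ii) it suffices to prove (i), and to show that $A_1^2<4A_0A_2$ where $\mu\ne0$.

*Near a double point*, (6) gives
$$Z\psi\ge\min(m/a,\,n/b)-O(\tau)-O(\varrho).$$
Also $\lambda=O(\mu)$ and $\kappa=O(\varrho^2)$. Therefore
$$A_0\ge c\mu^2,\qquad|A_1|\le c'\mu\varrho^2,\qquad A_2\ge c\varrho^2 .$$
Both claims follow for $\varrho\le\varrho_0$. The radius $\varrho_0$ can be chosen independently of $\sigma\in(0,1)$ and of all sufficiently small $\tau$.

*The remaining compact part of $D$* is covered by finitely many charts in which $D=\{y=0\}$ and the field $R_j$ or $R_v$ is $R_y$. Sufficiently near $D$, formula (5) holds, so $Z=R_y/b+O(\sigma)$. Hence
$$Z\psi=n/b+O(\sigma)+O(|y|).$$
Moreover $\lambda=\frac1b\iota_{R_y}\omega+O(\sigma\mu)$. The first term has size $O(\mu)$ and involves only $d\operatorname{Re}x$ and $d\operatorname{Im}x$. Its product with the leading term of (2) therefore vanishes. This gives
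$$A_0\ge c\mu^2,\qquad|A_1|\le c'\mu(\sigma+|y|),\qquad A_2\ge c,$$
with constants independent of the small parameters. Both claims follow for small $\sigma$ and $|y|$.

For (iii), recall that $o$ has been blown up. Thus $\nu_o$ has the local form $m'\log|x|+n'\log|y|+(\text{smooth})$, with positive weights on the auxiliary curves over $o$ and weight zero on the $\Sigma_v$. At points of these auxiliary curves not lying on any $\Sigma_v$, the computation for (i) applies, with no $O(\sigma)$ term. At a double point on $\Sigma_v$ we have $1-\chi\ge\sigma$, so
$$Z\nu_o\ge\sigma n'/b-O(\tau)-O(\varrho).$$
This is positive near the double point when $\tau$ is small compared with $\sigma$. Compactness of the auxiliary curves gives (iii). ∎

### 5.4. The 1-handlebody

We now work in the blown-down surface and put $\psi=-\infty$ on $E$. We take $\sigma$ small enough that $R_v+\sigma\tilde\zeta$ strictly increases a fixed Hermitian norm $|\cdot|$ on $N_v$ off the zero section.

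Choose $\varepsilon$ so small that Lemmas 1 and 5 apply on the balls $B_o=\{\nu_o\le\log\varepsilon\}$. Then choose $T$ so large that Lemmas 3 and 5 apply on $W=\{\psi\le-T\}$, and so that outside the balls $W$ lies in the region where $Z=R_v+\sigma\tilde\zeta$ and $R_v\psi>0$.

The part of $W$ over $\Delta_v$ is a 2-handle with core $\Delta_v$. Let $P$ be the closure of the complement of these handles in $W$. Let $U_v$ be the part of $W$ over $\partial\Delta_v$, and let $V_v$ be the part of $Y_T=\partial W$ over $\Delta_v$. Both are solid tori. With $Y^\circ=Y_T\cap P$ we have
$$\partial P=Y^\circ\cup\bigcup_vU_v,\qquad Y_T=Y^\circ\cup\bigcup_vV_v .$$

The field $Z$ points transversally out of $P$ along every face. Let $M$ be the contact manifold obtained by rounding the corners of $\partial P$ transversally to $Z$. Equivalently, $M$ is the space of local trajectories of $Z$ through $\partial P$. It is the union of $(Y^\circ,\ker\lambda)$ and the $(U_v,\ker\lambda)$. Let $L_v\subset U_v$ be the circle $\partial\Delta_v$, oriented as the boundary of $E_v\cap P$.

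**Lemma 6.** *After rounding corners, there is a diffeomorphism $P\cong H$ which restricts to a contactomorphism $M\cong\partial H$ taking each $L_v$ to $\Lambda_v$.*

*Proof.* By Lemma 5(iii), $Z$ is outwardly transverse to $\partial B_o$. It is tangent to the Lagrangian surface $E\setminus O$, so $E\cap\partial B_o$ is Legendrian. Lemma 1 identifies this link with $\Lambda(E,o)\subset(S^3,\xi_{std})$.

Put $P'=P\cup\bigcup_oB_o$. The field $Z$ is outwardly transverse to all faces of $P'$. Outside the balls it equals $R_v+\sigma\tilde\zeta$. There it has the Lyapunov function $h+|\cdot|^2$, and its only zeros are the saddles of $\zeta$ on the zero section.

Near a saddle, $Z$ is exactly the field (1), and $E$ is $\{p=0\}$. The stable manifold of the saddle is the core of the corresponding band. Thus $P'$ is obtained from the balls by attaching the ribbon handles of §2.3, up to moving the boundary along $Z$. Since $E$ is invariant under $Z$, the resulting Legendrian link is $\bigcup L_v$.

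Finally, $Z\psi\ge c$ on $P'\setminus P$. So every trajectory leaving $P$ goes on to leave $P'$, and every backward trajectory from $\partial P'$ meets $\partial P$ exactly once. The flow identifies the two rounded domains and their contact boundaries, fixing the $L_v$. ∎

### 5.5. The 2-handles

Near $\partial\Delta_v$ write $x=e^{s+i\theta}$, and write real covectors as $p_s\,ds+p_\theta\,d\theta$. By (4),
$$p_s-ip_\theta=yx^{k_v+1}.$$
Here $\zeta=-\partial_s$, so $\lambda=p_s\,ds+p_\theta\,d\theta+\sigma\,dp_s$. On $U_v\subset\{s=0\}$ this restricts to
$$\sigma\,dp_s+p_\theta\,d\theta .$$

The radial field in $(p_s,p_\theta)$ is a contact field transverse to $\partial U_v$, with dividing set $\{p_s=0\}$. Thus $U_v$ is a standard convex neighbourhood of $L_v$. The coordinates $(\theta,p_s,p_\theta)$ are positively oriented, and the contact framing is the constant framing in these coordinates.

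The framing of the 2-handle, which is also the meridian of $V_v$, is given by $\arg y=\mathrm{const}$. Along this curve,
$$p_s+ip_\theta=\bar y\,e^{-i(k_v+1)\theta}.$$
So **the handle framing is the contact framing minus $k_v+1$.**

This is also the framing of a Stein handle attached along any $k_v$-fold stabilization of $L_v$. Hence Lemma 6 gives $W_r\cong W$ for every admissible $r$, with $[E_v]$ the class of the $v$-th handle. By Lemma 2 and (Q5), $\langle c_1(W_r),[E_v]\rangle=r_v$. This proves Theorem B(1).

**Proposition 7.** *The structure $\xi_{can}$ is contactomorphic to $\xi_r$ for some admissible $r$.*

*Proof.* By Lemma 5(ii), $\lambda+t\gamma$ is a contact form on $Y_T$ for all $t>0$. Dividing by $1+t$ and letting $t\to\infty$ joins it to $\gamma$. By Lemma 3 it defines $\xi_{can}$. The form $\lambda$ itself is contact on $Y_T$ away from the cores $\{x=0\}$ of the $V_v$.

Choose $\beta:Y_T\to[0,1]$ equal to $1$ near these cores and supported in the interiors of the $V_v$. For small $t>0$, all the forms
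$$\lambda+t\big((1-u)+u\beta\big)\gamma,\qquad u\in[0,1],$$
are contact. Indeed, near the cores they equal $\lambda+t\gamma$. On the remaining compact set they are $C^1$-close to the contact form $\lambda$.

So $\lambda+t\beta\gamma$ defines $\xi_{can}$, and it equals $\lambda$ near $Y^\circ$. Therefore $(Y,\xi_{can})$ is obtained from $M$ by replacing each $U_v$ with a contact solid torus $V_v$. These solid tori are tight because $\xi_{can}$ is tight. The framing computation, (Q4) and Lemma 6 now give the result. ∎

## 6. Proofs of the theorems

First note that $\bar\xi_{can}$ is Milnor fillable. It is the canonical structure of the complex conjugate singularity, whose link is the same oriented manifold.

**Proof of Theorem B(2).** The inequality used here appears, for trees, in [BO3]. Suppose that $\xi_r\cong\xi_{can}$. Since $Q$ is nondegenerate, all classes in $H^2(W;\mathbb Z)$ restrict to torsion classes on $Y$. Apply (Q5) to $W_r$ and to $W$ with its original complex structure, for which $\langle c_1,[E_v]\rangle=-k_v$. By Theorem B(1) we obtain $r^TQ^{-1}r=k^TQ^{-1}k$, that is,
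$$\sum_{v,w}(-Q^{-1})_{vw}\,(k_vk_w-r_vr_w)=0 .$$

The matrix $-Q$ is positive definite and irreducible, with nonpositive off-diagonal entries. So all entries of its inverse are strictly positive. Since $|r_v|\le k_v$, every summand is nonnegative. Hence $r_vr_w=k_vk_w$ for all $v,w$, which means $r=\pm k$.

By Proposition 7, one of $\xi_k,\xi_{-k}$ is therefore contactomorphic to $\xi_{can}$. By Lemma 2 the other is contactomorphic to $\bar\xi_{can}$, and hence to $\xi_{can}$ by (Q2). ∎

**Proof of Theorems A and B(3).** By (Q2), any Milnor fillable structure on $Y$ is $\phi^*\xi_{can}$ for an orientation-preserving diffeomorphism $\phi$. By Proposition 4 it is isotopic to $\xi_{can}$ or $\bar\xi_{can}$. The same proposition gives the last assertion of Theorem A.

The $\xi_r$ are pairwise non-isotopic by Theorem B(1) and (Q6). If $k\ne0$, then $\xi_k$ and $\xi_{-k}$ are two non-isotopic Milnor fillable structures. They must represent the classes of $\xi_{can}$ and $\bar\xi_{can}$, which are therefore distinct.

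If $k=0$, then $Y=S^3/G$ with $G\subset SU(2)$. The $G$-invariant complex structures $\cos t\,I+\sin t\,J$ on $\mathbb C^2=\mathbb H$, for $0\le t\le\pi$, induce a path of contact structures on $Y$ from $\xi_{can}$ to $\bar\xi_{can}$. So there is a single Milnor fillable isotopy class, represented by $\xi_0$. ∎
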